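\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\kk}{\Bbbk}
\newcommand{\Pone}{\mathbb P^1}
\newcommand{\HP}{\mathbb{HP}^2}
\newcommand{\LL}{\mathbb L}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}

\title{A Three-Connected Compact Complex Fourfold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The smallest $3$-connected almost complex eight-manifold is
$\HP\#\HP\#(S^4\times S^4)$. We prove that it admits a complex structure,
and in fact infinitely many pairwise non-biholomorphic ones. Each has
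algebraic dimension one and is fibred over $\Pone$ by three-dimensional
complex tori, with five irreducible toroidal fibres and no multiple fibre.

The arithmetic input is a relation among five unipotent matrices in
$SL_6(\Z)$ for which the second exterior power is acyclic in every
characteristic. The period map is spliced together from twistor lines,
and no polarization is needed. The same construction gives a
$2$-connected compact complex $n$-fold of Euler characteristic $(n-1)!$
for every $n\geq3$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Background and main results}

Yau asked whether every closed almost complex manifold of real dimension
at least six admits a complex structure \cite[Problem~52]{Yau}. The
$(n-1)$-connected manifolds of dimension $2n$ are a basic test. Their
topology is classified, and for $n\geq3$ they cannot be K\"ahler.

In dimension six these are $S^6$ and the connected sums of copies of
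$S^3\times S^3$. All of them are now known to be complex. The sums were
treated by Calabi--Eckmann \cite{CE} and, following Clemens and Friedman,
by Lu--Tian \cite{LuTian}; see also \cite{ViaclovskyK3}. Alp\"oge
\cite{Alpoge} constructed a complex structure on $S^6$ from a family of
complex two-tori over $\Pone$; see also Engel \cite{Engel}. Related
constructions give $S^2\times S^4$ \cite{GFL,LLZ}, $T^2\times S^4$
\cite{GTY}, and rational homology six-spheres \cite{Yang}. The last of
these papers constructs local toroidal models in every dimension, and
leaves open the period and gluing data needed to make them global.

In dimension eight we know of no earlier $3$-connected complex manifold.
Such a manifold has positive Euler characteristic, so constructions of
Calabi--Eckmann type cannot produce it. Neither $S^8$ nor $\HP$ is almost
complex; see \cite{MullerGeiges} for almost complex structures in this
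dimension. The first candidate is
\[
 M_0=\HP\#\HP\#(S^4\times S^4).
\]
Indeed, every closed $3$-connected almost complex eight-manifold has
Euler characteristic at least six, and equality holds only for $M_0$
(Proposition~\ref{prop:smallest}). In this sense, asking for a complex
structure on $M_0$ is the eight-dimensional form of Hopf's problem.
We show that one exists.

\subsection*{The arithmetic statement}

Let $V=\Z\langle e_0,\ldots,e_4,\gamma\rangle$, with indices taken modulo
five. Define endomorphisms $n_i$ of $V$ by
\begin{equation}\label{eq:datum}
 n_i(e_{i+2})=e_i\quad(i\in\Z/5),\qquad n_0(\gamma)=e_4,
\end{equation}
all other values on basis vectors being zero. Put $N_i=n_{i+1}-n_i$ and
$T_i=I+N_i$. Section~\ref{sec:monodromy} attaches to each exterior power
$M$ of $V$ a three-term complex $C(M)$, which computes cohomology on the
base of the fibration.

\begin{theorem}[Five unipotent monodromies]\label{thm:arithmetic}
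We have $T_0T_1T_2T_3T_4=I$ and $N_i^2=0$. The images of
$N_0,\ldots,N_4$ are saturated, have ranks $3,2,2,2,2$, and together span
$\Z\langle e_0,\ldots,e_4\rangle$. Over every field,
\begin{enumerate}
\item[\textup{(i)}] $H_1C(V)=H_2C(V)=0$;
\item[\textup{(ii)}] the complex $C(\bigwedge^2V)$ is exact;
\item[\textup{(iii)}] $H_0C(\bigwedge^3V)=0$.
\end{enumerate}
\end{theorem}

\subsection*{The compact fourfolds}

\begin{theorem}[Complex structures on $M_0$]\label{thm:main}
The smooth manifold $\HP\#\HP\#(S^4\times S^4)$ admits infinitely many
pairwise non-biholomorphic complex structures $X$ with the following
properties.
\begin{enumerate}
\item[\textup{(i)}] There is a holomorphic map $f:X\to\Pone$ which, away
from five points, is a submersion with three-dimensional complex-torus
fibres.
\item[\textup{(ii)}] The five singular fibres are irreducible and
reduced, with normal crossings. Their toric ranks are $3,2,2,2,2$.
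\item[\textup{(iii)}] The algebraic dimension is one, and $f$ is the
algebraic reduction.
\item[\textup{(iv)}] $c_1=c_3=0$, $c_2^2=2$ and $c_4=6$.
\end{enumerate}
\end{theorem}

\subsection*{Other dimensions}

\begin{theorem}[Two-connected $n$-folds]\label{thm:all-dimensions}
For every $n\geq3$ there is a $2$-connected compact complex $n$-fold of
algebraic dimension one and Euler characteristic $(n-1)!$.
\end{theorem}

For $n=3$ this gives another proof that $S^6$ is complex. Products of
copies of $S^6$ and $M_0$ then give the following.

\begin{corollary}
For every $n\geq3$ other than $5$ there is a $3$-connected compact complex
$n$-fold with nonzero Euler characteristic.
\end{corollary}

We do not settle Yau's problem for the remaining $3$-connected
eight-manifolds. Remark~\ref{rem:numerics} explains why the calculation
behind Theorem~\ref{thm:arithmetic} is special to complex dimensions
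three and four.

\paragraph{Relation to earlier constructions.}
The general plan, a torus fibration over $\Pone$ completed by toroidal
fibres, is Alp\"oge's. The local models are Mumford's \cite{Mumford}, in
the unpolarized form of \cite{Yang}. Twistor families of tori go back to
Blanchard \cite{Blanchard}. Gao--Tang--Yan \cite{GTY} combine one twistor
line with two Tate fibres and a regluing by a translation. The idea of
gaining flexibility by inserting rational curves underlies \cite{GHS} and
Runge theorems such as \cite{Gournay}; see also Viaclovsky's use of combs
for the six-sphere \cite{ViaclovskyCombs}. The version needed here is
proved directly in Section~\ref{sec:periods}.

\subsection*{Organization}
Section~\ref{sec:monodromy} contains the lattice calculations, and
Section~\ref{sec:periods} constructs the periods.
Section~\ref{sec:local} builds the singular fibres and computes their
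cohomology in low degrees. Section~\ref{sec:global} assembles the compact
manifolds. Section~\ref{sec:topology} determines their topology and
proves Theorems~\ref{thm:main} and~\ref{thm:all-dimensions}.

\section{Unipotent monodromy data}\label{sec:monodromy}

\subsection{Clutching data and their complexes}

Let $V=\Z^{2g}$ with $g\geq2$. A \emph{clutching datum} is a cyclic
sequence $(n_i)_{i\in\Z/m}$ of endomorphisms of $V$ such that
\begin{itemize}
\item $n_in_j=0$ whenever $j\in\{i-1,i,i+1\}$;
\item each $N_i=n_{i+1}-n_i$ is nonzero and has saturated image $U_i$.
\end{itemize}
Put $A_i=I+n_i$ and $T_i=I+N_i$. Then
\begin{equation}\label{eq:AT}
 A_{i+1}=A_iT_i=T_iA_i,\qquad N_i^2=0,\qquad T_0T_1\cdots T_{m-1}=I.
\end{equation}
The rank $\rho_i$ of $N_i$ is at most $g$.

Mark points $p_0,\ldots,p_{m-1}$ in cyclic order on the unit circle of
$\Pone$. Take the constant local system $V$ on the inner and outer discs.
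Along the open arc from $p_{i-1}$ to $p_i$, identify the inner vector $v$
with the outer vector $A_iv$. This defines a local system $\LL$ on
$B^\circ=\Pone\setminus\{p_i\}$, with local monodromy $T_i^{\pm1}$ at
$p_i$. Write $j:B^\circ\hookrightarrow\Pone$ for the inclusion.

Fix a field $\kk$. Let $M$ be a $\kk$-linear representation of the group
generated by the $A_i$, for instance an exterior power of $V\otimes\kk$.
Let $D_i$ be the endomorphism $A_{i+1}-A_i$ of $M$. Since $\sum D_i=0$,
we have a complex, placed in degrees $2,1,0$:
\[
 C(M):\qquad M\xrightarrow{\ x\mapsto(D_ix)_i\ }\bigoplus_iD_iM
 \xrightarrow{\ \mathrm{sum}\ }M.
\]
By \eqref{eq:AT}, $D_i$ has the same kernel and image as $T_i-I$ on $M$.
Hence $H_2C(M)$ and $H_0C(M)$ are the invariants and the coinvariants of
the $T_i$. In particular, $C(M)$ is exact if both of these vanish and
$\sum\dim D_iM=2\dim M$.

\begin{lemma}[Cohomology on the base]\label{lem:base}
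The space $H^a(\Pone,j_*\bigwedge^q(\LL\otimes\kk)^*)$ is dual to
$H_aC(\bigwedge^q(V\otimes\kk))$.
\end{lemma}

\begin{proof}
Put $M=\bigwedge^q(V\otimes\kk)$. Use the cell structure with $m$
vertices, $m$ arcs and two discs, and write covectors in the outer
trivialization. The stalk at $p_i$ is $\ker D_i^{\mathsf T}$. Up to signs,
the cellular differentials are
\[
 (\varphi_i)\longmapsto(\varphi_i-\varphi_{i-1}),\qquad
 (\psi_i)\longmapsto\Bigl(\sum\psi_i,\ \sum A_i^{\mathsf T}\psi_i\Bigr).
\]
The map $(\psi_i)\mapsto\sum\psi_i$ is onto, so we may discard its target
and pass to its kernel. Taking differences identifies that kernel with
$(M^*)^m/M^*$. The remaining differential becomes
$(\varphi_i)\mapsto-\sum D_i^{\mathsf T}\varphi_i$. The cohomology is
therefore that of
\[
 M^*\longrightarrow\bigoplus_iM^*/\ker D_i^{\mathsf T}\longrightarrow M^*,
\]
which is the dual of $C(M)$.
\end{proof}

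\begin{lemma}[Rank on the second exterior power]\label{lem:rank}
If $N$ is an endomorphism of $\kk^k$ of rank $\rho$ with $N^2=0$, then
$\bigwedge^2(I+N)-I$ has rank $\rho(k-1-\rho)$.
\end{lemma}

\begin{proof}
Choose a basis $u_a,w_a,v_c$ with $Nw_a=u_a$ and $Nv_c=0$. The image has
as a basis the elements $u_a\wedge u_b$ and $u_a\wedge w_b+w_a\wedge u_b$
for $a<b$, together with all $u_a\wedge v_c$. Their number is
$\rho(\rho-1)+\rho(k-2\rho)$.
\end{proof}

\subsection{The five-point datum}

\begin{proof}[Proof of Theorem~\ref{thm:arithmetic}]
Put $V_0=\Z\langle e_0,\ldots,e_4\rangle$. By \eqref{eq:datum}, $n_in_j$
can be nonzero only for $j=i+2$ or $(i,j)=(2,0)$. The nonzero values of
the $N_i$ on basis vectors are
\[
 N_ie_{i+2}=-e_i,\qquad N_ie_{i+3}=e_{i+1},\qquad
 N_0\gamma=-e_4,\qquad N_4\gamma=e_4.
\]
Thus $U_0=\langle e_0,e_1,e_4\rangle$ and
$U_i=\langle e_i,e_{i+1}\rangle$ for $i\neq0$. So \eqref{eq:datum} is a
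clutching datum, and the first assertions follow. From now on all
lattices are tensored with $\kk$.

\medskip\noindent\emph{The first exterior power.}
On $V_0$ the five maps $N_i$ have rank two, no common kernel, and images
that span $V_0$. Hence $C(V_0)$ is exact. The quotient $C(V)/C(V_0)$ is
$\kk\gamma\to\kk e_4\to\kk\gamma$, where the middle term comes from $i=0$.
Its first arrow is bijective. This proves (i).

\medskip\noindent\emph{The second exterior power.}
The elements $a_j=e_j\wedge e_{j+1}$ and $b_j=e_j\wedge e_{j+2}$ form a
basis of $\bigwedge^2V_0$. The nonzero values of $A_i-I$ on this basis are
\[
 a_{i+1}\longmapsto-a_i,\qquad a_{i+2}\longmapsto-b_{i+3},\qquad
 b_{i+2}\longmapsto-a_{i+4}.
\]
For $x=\sum(x_ja_j+y_jb_j)$ it follows that
\[
 D_ix=(x_{i+1}-y_{i+3})\,a_i-x_{i+3}\,b_{i+4}
      +x_{i+2}\,(b_{i+3}-a_{i+1})+y_{i+2}\,a_{i+4}.
\]
Each $D_i$ therefore has rank four. Its image contains $a_i$ and
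$b_{i+4}$, so there are no coinvariants. The last two coefficients, as $i$
varies, recover all coordinates of $x$, so there are no invariants. The
three terms of $C(\bigwedge^2V_0)$ have dimensions $10,20,10$, and the
complex is exact.

Next consider the equivariant sequence
\begin{equation}\label{eq:wedge}
 0\longrightarrow{\textstyle\bigwedge^q}V_0\longrightarrow
 {\textstyle\bigwedge^q}V\longrightarrow
 {\textstyle\bigwedge^{q-1}}V_0\longrightarrow0.
\end{equation}
For $q=2$ the ranks of $D_i$ on the outer terms are $4$ and $2$. On the
middle term the rank is $\rho_i(5-\rho_i)=6$, by Lemma~\ref{lem:rank}.
Since the ranks add, \eqref{eq:wedge} induces a short exact sequence of
complexes. This proves (ii).

\medskip\noindent\emph{The third exterior power.}
All $A_i$ have determinant one on $V_0$, so $\bigwedge^3V_0$ is dual to
$\bigwedge^2V_0$ and has no coinvariants. Now (iii) follows from
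\eqref{eq:wedge} with $q=3$.
\end{proof}

\subsection{Data of arbitrary rank}

\begin{proposition}\label{prop:all-ranks}
For every $g\geq2$ there is a clutching datum on $V=V_0\oplus\Z\gamma$,
of rank $2g$, with $\sum U_i=V_0$, with one $\rho_i$ equal to $g$ and all
others equal to one, and with
\[
 H_1C(V)=0,\qquad H_0C({\textstyle\bigwedge^2}V)=0
\]
over every field.
\end{proposition}

\begin{proof}
Put $r=2g-1$ and let $V_0$ have basis $e_1,\ldots,e_r$, with indices
modulo $r$. Let $E_i$ send $e_{i+g}$ to $e_i$, and let $E_*$ send $\gamma$
to $e_g$; both vanish on the other basis vectors. Take the cyclic sequence
\[
 0,\quad E_*+\sum_{i=1}^{g-1}E_i,\quad E_*+\sum_{i=2}^{g-1}E_i,\quad
 \ldots,\quad E_*,\quad E_g,\quad0,\quad E_{g+1},\quad0,\quad\ldots,\quad
 0,\quad E_r.
\]
The maps $E_*,E_1,\ldots,E_{g-1}$ take values in
$\langle e_1,\ldots,e_g\rangle$ and vanish on it. The maps $E_*$ and $E_g$
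take values in $\Z e_g$ and vanish on it. So this is a clutching datum.
Its first difference has rank $g$, and the others have rank one.

The restrictions of the local monodromies to $V_0$ include $I-E_i$ for
every $i$. Since $i\mapsto i+g$ is an $r$-cycle and $r\geq3$, these
generate $SL_r(\Z)$. Over any field, $V_0$ therefore has no invariants or
coinvariants, and $\bigwedge^2V_0$ has no coinvariants. By
\eqref{eq:wedge}, neither has $\bigwedge^2V$. The ranks of the differences
on $V_0$ add up to $(g-1)+(g-1)+2g=2r$, so $C(V_0)$ is exact. As before,
$C(V)/C(V_0)$ consists of three lines, with first arrow bijective.
\end{proof}

\begin{remark}[The two exceptional ranks]\label{rem:numerics}
Suppose $V_0$ has odd rank $r\geq3$ and both $C(V_0)$ and
$C(\bigwedge^2V_0)$ are exact. Let $\rho_i'$ be the nonzero ranks of the
$N_i$ on $V_0$. Counting dimensions with Lemma~\ref{lem:rank} gives
$\sum\rho_i'=2r$ and $\sum\rho_i'^2=r(r-1)$. As $\rho_i'\leq(r-1)/2$,
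every $\rho_i'$ equals $(r-1)/2$. This number must divide $2r$, so $r=3$
or $r=5$. These two cases lead to $S^6$ and to $M_0$.
\end{remark}

\section{Period families}\label{sec:periods}

Fix a clutching datum in which exactly one $\rho_i$ equals $g$.

\subsection{Admissible planes}

Near a marked point choose a coordinate $t$ and put
$\ell=\log t/(2\pi i)$. Write the counterclockwise monodromy as $I+N$,
with $U=NV$ of rank $\rho$. For a multivalued flat section $v$, the section
$\widetilde v=v-\ell Nv$ is single-valued. Declaring these sections to
trivialize the bundle at $t=0$ extends $\LL\otimes\mathcal O$ to a vector
bundle $\mathcal F$ on $\Pone$, Deligne's canonical extension. Its fibre
at the marked point is identified with $V_\C$.

Let $K\subset\mathcal F_z$ be a complex $g$-plane. If $z\in B^\circ$, call
$K$ \emph{nondegenerate} when $\LL_z\otimes\R\to\mathcal F_z/K$ is
bijective. If $z$ is marked, call $K$ nondegenerate when
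\begin{equation}\label{eq:limit}
 K\cap U_\C=0\quad\text{and}\quad
 (\ker N/U)\otimes\R\longrightarrow V_\C/(K+U_\C)\ \text{ is bijective}.
\end{equation}

\begin{lemma}\label{lem:open}
The nondegenerate planes form an open subset of the Grassmann bundle of
$\mathcal F$ over $\Pone$.
\end{lemma}

\begin{proof}
Only marked points need attention. Choose a basis $u_a,v_c,w_a$ of $V$
with $Nw_a=u_a$ and $Nv_c=0$. Let $(t,K')$ tend to $(0,K)$ with $t\neq0$.
The periods are the images in $\mathcal F_t/K'$ of $u_a$, $v_c$ and
$\widetilde w_a+\ell u_a$. From the last of these subtract
$(\operatorname{Re}\ell)u_a$, and divide by $\operatorname{Im}\ell$, which
tends to $+\infty$. The resulting vectors converge to the images of
$u_a,v_c,iu_a$ in $V_\C/K$. These form a real basis by \eqref{eq:limit}.
\end{proof}

The local system $\LL$ is orientable. A nondegenerate plane at a point of
$B^\circ$ orients it. By the proof just given, so does a nondegenerate
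plane at a marked point, through the nearby planes. At a point with
$\rho=g$ only one orientation occurs, and we fix that orientation. At a
point with $\rho<g$ both occur: take $K$ to be spanned by the $w_a$ and a
lift of the $(0,1)$-space of any complex structure on
$(\ker N/U)\otimes\R$.

A plane is \emph{admissible} if it is nondegenerate and induces the fixed
orientation. A $g$-tuple of vectors is admissible if it spans an
admissible plane. Both conditions are open.

Over $B^\circ$, a tuple $(s_1,\ldots,s_g)$ is admissible exactly when its
real and imaginary parts form a real basis with the appropriate
orientation. The admissible tuples at such a point thus form a copy of
$GL^+_{2g}(\R)$. If $(s_1,\ldots,s_g)$ is admissible, then so is
\begin{equation}\label{eq:twistor}
 (\lambda s_1+\mu\bar s_2,\ \lambda s_2-\mu\bar s_1,\ s_3,\ldots,s_g)
 \qquad\text{for all }(\lambda,\mu)\in\C^2\setminus\{0\}.
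\end{equation}
Indeed, this tuple together with its conjugate has determinant
$(|\lambda|^2+|\mu|^2)^2$ relative to the original one. These planes form
a twistor line.

\subsection{Splicing along circles}

Split $\mathcal F$ as a sum of line bundles. A \emph{Laurent tuple} is a
$g$-tuple of meromorphic sections of $\mathcal F$ that are holomorphic on
$\C^*$. In the resulting trivialization over $\C$ it is a matrix of
Laurent polynomials in $z$. We call it admissible at $0$ or $\infty$ if it
becomes holomorphic and admissible there after its columns are multiplied
by suitable powers of $z$.

Two Laurent tuples $\ba,\bb$ are \emph{linked at radius} $r$ if there is a
nonempty set $I\subset\{1,\ldots,g\}$ with two properties. First,
$a_i=b_i$ for $i\notin I$. Second, for all $|z|=r$ and
$(\lambda,\mu)\neq(0,0)$, the tuple with columns
\[
 \lambda a_i+\mu b_i\quad(i\in I),\qquad a_i\quad(i\notin I)
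\]
is admissible at $z$. It suffices to test a compact set of pairs
$(\lambda,\mu)$, so the second property persists under small changes of
$r$, $\ba$ and $\bb$.

\begin{lemma}[Splicing]\label{lem:splice}
Let $0=r_0<r_1<\cdots<r_k<r_{k+1}=\infty$, with $k\geq1$. Let
$\ba^0,\ldots,\ba^k$ be Laurent tuples such that $\ba^j$ is admissible on
$r_j\leq|z|\leq r_{j+1}$, and such that $\ba^{j-1}$ and $\ba^j$ are linked
at radius $r_j$. Then $\mathcal F$ has everywhere admissible holomorphic
subbundles of arbitrarily negative degree.
\end{lemma}

\begin{proof}
Let $I_j$ be the index set of the $j$th link. For a large integer $d$ put
\[
 \omega_{ij}=\prod_{l\leq j,\ i\in I_l}(z/r_l)^d,\qquad
 s_i=a_i^0+\sum_{j:\ i\in I_j}\omega_{ij}\,a_i^j.
\]
Choose $\eta>0$ so that the annuli $\bigl||z|-r_j\bigr|\leq\eta$ are
disjoint subsets of $\C^*$ and each link persists throughout its annulus.

On $r_j+\eta\leq|z|\leq r_{j+1}-\eta$ one term dominates each column:
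$s_i/\omega_{ij}\to a_i^j$ uniformly as $d\to\infty$. The same holds on
the discs $|z|\leq r_1-\eta$ and $|z|\geq r_k+\eta$, after the fixed
rescaling of the columns by powers of $z$. Here we use that the poles of
the $a_i^l$ have order independent of $d$. So $(s_1,\ldots,s_g)$ is
admissible on all these sets for large $d$.

On the annulus around $r_j$ put $w=(z/r_j)^d$. Uniformly there,
\[
 \frac{s_i}{(1+|w|)\,\omega_{i,j-1}}
 =\frac{a_i^{j-1}+w\,a_i^j}{1+|w|}+o(1)\quad(i\in I_j),\qquad
 \frac{s_i}{\omega_{ij}}=a_i^j+o(1)\quad(i\notin I_j).
\]
By the link condition, the main terms lie in a compact set of admissible
tuples that does not depend on $d$.

Thus for large $d$ the $s_i$ span an admissible holomorphic subbundle on
all of $\Pone$. Its degree is a constant minus $d\sum_j|I_j|$.
\end{proof}

\begin{proposition}[Existence of periods]\label{prop:periods}
The bundle $\mathcal F$ has everywhere admissible holomorphic subbundles
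$K$ of rank $g$ and of arbitrarily negative degree.
\end{proposition}

\begin{proof}
We construct a chain as in Lemma~\ref{lem:splice}.

\medskip\noindent\emph{The unit circle.}
Choose an admissible tuple at each marked point. By Lemma~\ref{lem:open}
and the connectedness of $GL_{2g}^+(\R)$, these extend to a continuous
admissible tuple along the unit circle. Approximating it uniformly gives a
Laurent tuple $\ba^*$ that is admissible on an annulus
$1-\delta\leq|z|\leq1+\delta$.

\medskip\noindent\emph{A path through the inner disc.}
Choose a Laurent tuple $\ba^0$ admissible on a small disc $|z|\leq r'$,
and put $r''=1-\delta$. The system $\LL$ is constant on the inner disc.
So $\ba^0$ on $|z|=r'$ and $\ba^*$ on $|z|=r''$ are loops in
$GL_{2g}^+(\R)$. This group has fundamental group $\Z/2$, and multiplying
one column by $z$ changes the class of a loop. We may therefore assume
that the two loops are homotopic. They then bound a continuous admissible
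tuple on $r'\leq|z|\leq r''$.

On each circle $|z|=r$, replace this tuple by its de la Vall\'ee Poussin
mean of a fixed large order. These means converge uniformly and reproduce
trigonometric polynomials of low degree. We obtain a continuous path
$r\mapsto\ba(r)$ in a finite-dimensional space of Laurent tuples, with
$\ba(r')=\ba^0$ and $\ba(r'')=\ba^*$, such that $\ba(r)$ is admissible on
$|z|=r$.

\medskip\noindent\emph{From a path to a chain.}
Fix $r\in[r',r'']$. Choose Laurent sections $b_i$ that are uniformly close
to $\overline{a_i(r)}$ on $|z|=r$. Let $r_-<r_+$ be near $r$, and start
with $\ba(r_-)$. For $i=1,\ldots,g-1$ in turn, make two replacements.
First replace columns $i,i+1$ by $b_{i+1},-b_i$. Then replace them by the
corresponding columns of $\ba(r_+)$. After $2g-2$ replacements we reach
$\ba(r_+)$.

The pencil joining two consecutive tuples is close to a twistor line
\eqref{eq:twistor} through $\ba(r)$. Hence there is an interval around $r$
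such that, for $r_\pm$ in this interval, consecutive tuples are linked at
every radius in the interval. In particular each of them is admissible at
all these radii. Assign to the links any increasing radii between $r_-$
and $r_+$. By compactness of $[r',r'']$, finitely many such chains join
$\ba^0$ to $\ba^*$.

The same argument in the outer disc joins $\ba^*$ to a tuple that is
admissible near $\infty$. Lemma~\ref{lem:splice} applies to the combined
chain.
\end{proof}

Fix such a subbundle $K$ and put $Q=\mathcal F/K$. Then $Q/\LL\to B^\circ$
is a holomorphic family of complex $g$-tori with first homology $\LL$.

\section{Local completions}\label{sec:local}

Fix a marked point, keep the notation $t,\ell,N,U,\rho$, and put
$h=g-\rho$.

\subsection{The toroidal model}

Triangulate $\R^\rho$ by cutting each unit lattice cube into $\rho!$
unimodular simplices in the standard translation-invariant way. The cones
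over these simplices, placed at height one, define a smooth toric manifold
$Y$ with a height function $t:Y\to\C$; see \cite{Mumford} and
\cite[Section~7]{Yang}. A maximal simplex gives a chart $\C^{\rho+1}$ in
which $t=z_0\cdots z_\rho$. The set $t\neq0$ is the torus, with
coordinates $(x,t)\in(\C^*)^\rho\times\C^*$. For $\nu\in\Z^\rho$ the map
$(x,t)\mapsto(t^\nu x,t)$ extends to $Y$ and translates the triangulation
by $\nu$.

For $0<|t|\leq\frac12$ put $y=\log|x|/\log|t|\in\R^\rho$. Let $b_i(y)$ be
the barycentric coordinates of $y$ with respect to a maximal simplex. In
the chart of that simplex, $\log|z_i|=b_i(y)\log|t|$. This has two
consequences.
\begin{enumerate}
\item[(a)] The function $y$ is bounded on the part of any compact set
where it is defined. Indeed, upper bounds on the $|z_i|$ give lower bounds
on the $b_i$, and $\sum b_i=1$.
\item[(b)] A set on which $y$ is bounded is relatively compact in $Y$.
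Indeed, $|z_i|\leq1$ in the chart of a simplex containing $y$.
\end{enumerate}

Identify $U$ with $\Z^\rho$. By \eqref{eq:limit} we can trivialize $Q$
near $t=0$ as $\C^\rho\oplus\C^h$ so that $U$ maps to the standard lattice
$\Z^\rho\oplus0$. For $\lambda\in V$, write the image of
$\widetilde\lambda$ as $(\alpha_\lambda(t),\beta_\lambda(t))$. These
functions are holomorphic at $0$, and the period of $\lambda$ is
$(\alpha_\lambda+\ell N\lambda,\beta_\lambda)$. The group $\Gamma=V/U$
acts on $W=\{|t|<\epsilon\}\times\C^h\subset Y\times\C^h$ by
\begin{equation}\label{eq:action}
 \lambda\cdot(x,t,\zeta)=
 \bigl(t^{N\lambda}e^{2\pi i\alpha_\lambda(t)}x,\ t,\
 \zeta+\beta_\lambda(t)\bigr).
\end{equation}

\begin{proposition}[Completion of the torus family]\label{prop:completion}
For small $\epsilon$, the quotient $\mathcal N=W/\Gamma$ is a complex
manifold, proper over the disc $|t|<\epsilon$, and equal to $Q/\LL$ over
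the punctured disc. Its central fibre is irreducible and reduced, with
normal crossings. The zero section extends across it, and $U$ dies in
$\pi_1(\mathcal N)$. There is a diffeomorphism over the disc from
$\mathcal N$ to
\[
 \bigl(\{|t|<\epsilon\}/\Z^\rho\bigr)\times T^{2h},
\]
where $\Z^\rho$ acts on $Y$ by $(x,t)\mapsto(t^\nu x,t)$.
\end{proposition}

\begin{proof}
Where $t\neq0$, the element $\lambda$ translates $(y,\zeta)$ by
\[
 L_t\lambda=\Bigl(N\lambda-\frac{2\pi\operatorname{Im}\alpha_\lambda(t)}
 {\log|t|},\ \beta_\lambda(t)\Bigr).
\]
As $t\to0$, the real-linear maps $L_t$ converge to
$(N,\beta(0)):\Gamma\otimes\R\to\R^\rho\times\C^h$. This limit is
invertible by \eqref{eq:limit}. So for small $\epsilon$ both $L_t$ and
$L_t^{-1}$ are uniformly bounded.

If a translate of one relatively compact open set meets another, they meet
at a point with $t\neq0$. By (a) this bounds $\lambda$. The action is
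therefore properly discontinuous. It is free because $\Gamma$ is
torsion-free.

Over a smaller closed disc, every orbit with $t\neq0$ meets a fixed set on
which $(y,\zeta)$ is bounded. The closure of this set is compact by (b).
Its translates form a locally finite closed family covering a dense
subset, so they also cover the part over $t=0$. This proves properness.

Exponentiating the first $\rho$ coordinates identifies the part over
$t\neq0$ with $Q/\LL$. The central fibre is locally $z_0\cdots z_k=0$. It
is irreducible because $N:\Gamma\to\Z^\rho$ is onto. The section $x=1$,
$\zeta=0$ is $(t,1,\ldots,1)$ in the chart of a simplex with vertex $0$,
so it extends. The compact torus $(S^1)^\rho$ acts on $\mathcal N$ with
fixed points, and its orbits represent $U$. Hence $U$ dies in
$\pi_1(\mathcal N)$.

For the last assertion split $\Gamma=\Z^\rho\oplus(\ker N/U)$. For
$s\in[0,1]$ replace $\alpha$ by $s\alpha$, replace $\beta$ by $s\beta$ on
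the first summand, and replace $\beta(t)$ by $\beta(st)$ on the second.
The bounds above are uniform in $s$. We obtain a family that is proper
over the product of the disc and $[0,1]$, with the product model at $s=0$.
In each local chart, $\partial/\partial s$ has a lift that annihilates
$t$. Patch these lifts by a partition of unity and integrate.
\end{proof}

\subsection{Specialization in low degrees}

\begin{proposition}[Invariant cycles]\label{prop:specialization}
Let $F_0$ be the central fibre of $\mathcal N$ and $F$ a nearby fibre. For
every field $\kk$, the specialization map
\[
 H^q(F_0;\kk)\longrightarrow H^q(F;\kk)^{I+N}
\]
is injective for $q\leq3$ and bijective for $q\leq2$. Moreover
$e(F_0)=g!$ if $\rho=g$, and $e(F_0)=0$ otherwise.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:completion} and the K\"unneth formula, it
suffices to treat the untwisted model with $h=0$.

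\medskip\noindent\emph{The collapse map.}
We recall the usual description of Clemens's collapse \cite{Clemens} in
this case. Let $P$ be the part of the nonnegative real locus of $Y$ over
a small interval $[0,\epsilon']$, taken modulo $\Z^\rho$. It is a compact
manifold with corners. Its boundary $P_0=\{t=0\}$ is the cell complex dual
to the triangulation of $T^\rho=\R^\rho/\Z^\rho$; see
\cite[Section~4.1]{Fulton}. For a simplex $\sigma$, let
$\langle\sigma\rangle$ be the span of its edge vectors.

By polar decomposition, the preimage of $[0,\epsilon']$ in $\mathcal N$ is
the quotient of $P\times(S^1)^\rho$ in which the subtorus with lattice
$\langle\sigma\rangle$ is collapsed over the open cell dual to $\sigma$.
Patching the vector fields $\sum\partial/\partial z_i$ of the real charts
gives a field that points inward along $P_0$ and increases $t$. Its flow
identifies $P$ with $P_0\times[0,1]$. So the preimage of $[0,\epsilon']$
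is the mapping cylinder of the collapse
\[
 c:F\simeq P_0\times(S^1)^\rho\longrightarrow F_0,
\]
and specialization is $c^*$.

Filter both spaces by the skeleta of $P_0$. In the two homology spectral
sequences, $c$ induces the quotient map
\[
 E^1_{a,b}(F)=\bigoplus_{\dim\sigma=\rho-a}{\textstyle\bigwedge^b}\kk^\rho
 \longrightarrow
 E^1_{a,b}(F_0)=\bigoplus_{\dim\sigma=\rho-a}
 {\textstyle\bigwedge^b}\bigl(\kk^\rho/\langle\sigma\rangle\bigr).
\]
Each row is a simplicial cochain complex of $T^\rho$, in degree
$k=\rho-a$. Only the cells with $a=0$ contribute to the Euler
characteristic, so $e(F_0)=\rho!$. The right-hand group vanishes for
$b>a$. Thus only the rows $b=0,1$ occur for $F_0$ in total degree at most
three. On row zero, $c$ is an isomorphism.

\medskip\noindent\emph{Row one.}
The kernel on this row is the complex
$\mathcal K^k=\bigoplus_{\dim\sigma=k}\langle\sigma\rangle$. Let
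$\kk^\sigma$ be the vector space on the vertices of a simplex of
$\R^\rho$. The sequences
\[
 0\longrightarrow\langle\sigma\rangle\longrightarrow\kk^\sigma
 \xrightarrow{\ \mathrm{sum}\ }\kk\longrightarrow0
\]
give a short exact sequence of complexes. Modulo translation, a pair
consisting of a simplex and one of its vertices is a simplex containing
$0$. The middle complex is therefore the cochain complex of the star of
$0$ relative to its boundary. Its cohomology is $\kk$ in degree $\rho$,
and this maps isomorphically to $H^\rho(T^\rho;\kk)$. Hence the connecting
map
\[
 H^{k-1}(T^\rho;\kk)\longrightarrow H^k(\mathcal K)
\]
is an isomorphism for $0\leq k\leq\rho$.

Sending a vertex $v$ to $(v,1)$ maps the sequence above to the extension
of local systems $0\to\kk^\rho\to\kk^{\rho+1}\to\kk\to0$, with monodromy
$(v,s)\mapsto(v+s\nu,s)$. So the composite
$H^{k-1}(T^\rho;\kk)\to H^k(\mathcal K)\to H^k(T^\rho;\kk^\rho)$ is, up to
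sign,
\[
 \omega\longmapsto(\theta_1\wedge\omega,\ldots,\theta_\rho\wedge\omega),
\]
where the $\theta_i$ are the standard basis of $H^1(T^\rho;\kk)$. This map
is injective for $k\leq\rho$. The long exact sequence now shows that
$E^2_{a,1}(F)\to E^2_{a,1}(F_0)$ is onto for all $a$, and that
$\dim E^2_{1,1}(F_0)=\rho^2-\binom\rho2$.

\medskip\noindent\emph{Conclusion.}
The spectral sequence of the product $F$ degenerates at $E^2$. So every
class of $E^2(F_0)$ in total degree at most three is a permanent cycle
coming from $F$. It follows that $c_*$ is onto in degrees at most three,
and that no differential hits total degree at most two. Thus $c^*$ is
injective in degrees at most three, and
\[
 \dim H^1(F_0;\kk)=\rho,\qquad \dim H^2(F_0;\kk)=\rho^2.
\]
The invariants in $H^1(F;\kk)$ have dimension $\rho$. By
Lemma~\ref{lem:rank}, those in $H^2(F;\kk)$ have dimension
$\binom{2\rho}2-\rho(\rho-1)=\rho^2$.
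\end{proof}

\section{Global compactification and algebraic reduction}\label{sec:global}

Assume from now on that exactly one $\rho_i$ equals $g$, and that
\begin{equation}\label{eq:corank}
 V=V_0\oplus\Z\gamma,\qquad V_0=\sum_iU_i.
\end{equation}
The data of Theorem~\ref{thm:arithmetic} and
Proposition~\ref{prop:all-ranks} satisfy these conditions.

Glue the completions of Proposition~\ref{prop:completion} to $Q/\LL$. This
gives a proper map $X'\to\Pone$ with a section. Over a small disc $\Delta$
about the unmarked point $z=0$, the vector $\gamma$ defines a holomorphic
section $\gamma(z)$ of $Q$. Translation by
\begin{equation}\label{eq:twist}
 \frac{\log z}{2\pi i}\,\gamma(z)
\end{equation}
is a well-defined automorphism of $Q/\LL$ over $\Delta\setminus\{0\}$. Use
it to glue $X'|_\Delta$ to $X'|_{\Pone\setminus\{0\}}$. The pieces are
Hausdorff and proper over the members of an open cover of $\Pone$. We
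obtain a compact connected complex manifold $X$ of dimension $g+1$, with a
holomorphic map
\[
 f:X\longrightarrow\Pone.
\]
It has the same fibres and the same monodromy as $X'$.

\begin{proposition}[Algebraic reduction]\label{prop:reduction}
Suppose $\bigwedge^2V\otimes\mathbb Q$ has no coinvariants. Then $X$ has
algebraic dimension one and $f$ is its algebraic reduction. The degree of
$K$ is a biholomorphic invariant of $X$.
\end{proposition}

\begin{proof}
A divisor dominating $\Pone$ would cut a nonzero effective divisor on a
general fibre. Its class would be monodromy-invariant, and nonzero because
the fibre is K\"ahler. This contradicts the hypothesis. So a meromorphic
function on $X$ has no poles on a general fibre. It is constant on that
fibre and descends to $\Pone$.

Consequently a biholomorphism between two such manifolds covers an
automorphism of $\Pone$ and identifies the local systems $\LL$. Over
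$B^\circ$, the plane $K_z$ is the annihilator of the holomorphic one-forms
on the fibre, so it is preserved. The canonical extension is functorial,
and a subbundle is determined by its restriction to $B^\circ$. Hence the
two degrees agree.
\end{proof}

\section{Topology of the compact manifolds}\label{sec:topology}

\subsection{Connectivity}

\begin{proposition}\label{prop:connectivity}
The manifold $X$ is simply connected, and $e(X)=g!$.
\begin{enumerate}
\item[\textup{(i)}] If $H_1C(V)$ and $H_0C(\bigwedge^2V)$ vanish over
every field, then $X$ is $2$-connected.
\item[\textup{(ii)}] If in addition $H_2C(V)$, $H_1C(\bigwedge^2V)$ and
$H_0C(\bigwedge^3V)$ vanish over every field, then $X$ is $3$-connected.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X_\infty$ be the part of $X$ over the complement of $\Delta$. Its
fundamental group is generated by $V$ and by the lifts of the meridians
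along the zero section. The latter are trivial, because the section
extends across the marked points. Each $U_i$ dies by
Proposition~\ref{prop:completion}. By \eqref{eq:corank}, $\pi_1(X_\infty)$
is generated by $\gamma$.

The lift of $\partial\Delta$ along the zero section bounds a disc in
$X_\infty$. By \eqref{eq:twist}, the product of this loop with
$\gamma^{\pm1}$ bounds a disc over $\Delta$. Van Kampen's theorem gives
$\pi_1(X)=1$.

Smooth fibres have Euler characteristic zero. So $e(X)$ is the sum of the
Euler characteristics of the singular fibres, which is $g!$ by
Proposition~\ref{prop:specialization}.

Fix a field $\kk$ and consider the Leray spectral sequence
$E_2^{a,q}=H^a(\Pone,R^qf_*\kk)$. By
Proposition~\ref{prop:specialization}, the natural map
\[
 R^qf_*\kk\longrightarrow j_*{\textstyle\bigwedge^q}(\LL\otimes\kk)^*
\]
is an isomorphism for $q\leq2$ and is injective for $q=3$.
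Lemma~\ref{lem:base} therefore computes $E_2^{a,q}$ for $q\leq2$, and
embeds $E_2^{0,3}$ in the dual of $H_0C(\bigwedge^3V)$.

By \eqref{eq:corank}, $E_2^{0,1}$ is one-dimensional. So is $E_2^{2,0}$.
Since $H^1(X;\kk)=0$, the differential between them is injective, hence
bijective. The other terms of total degree two are $E_2^{1,1}$ and
$E_2^{0,2}$, and they vanish in case (i). The terms of total degree three
are $E_2^{2,1}$, $E_2^{1,2}$ and $E_2^{0,3}$, and they vanish in case
(ii).

As $\kk$ is arbitrary, the integral homology vanishes in the same degrees.
The Hurewicz theorem completes the proof.
\end{proof}

\subsection{The diffeomorphism type}

We use two classification results. By Wall \cite{Wall}, a closed oriented
smooth $3$-connected eight-manifold is determined, up to connected sum
with a homotopy sphere, by its intersection form on $H^4$ together with
the class $p_1/2$. By Kramer--Stolz \cite[Theorem~A]{KramerStolz},
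$\HP\#\Sigma$ is diffeomorphic to $\HP$ for every homotopy eight-sphere
$\Sigma$.

\begin{proposition}[The smallest candidate]\label{prop:smallest}
Let $M$ be a closed $3$-connected almost complex eight-manifold. Then
$e(M)\geq6$. If $e(M)=6$, then $c_2^2=2$ and $M$ is diffeomorphic to
$M_0$.
\end{proposition}

\begin{proof}
Write $e=c_4=2+b_4$, and let $\tau$ be the signature. Since $c_1=c_3=0$,
we have $p_1=-2c_2$ and $p_2=c_2^2+2c_4$. The signature theorem and the
formula for the Todd genus give
\[
 45\tau=3c_2^2+14e,\qquad 720\operatorname{Td}=3c_2^2-e,\qquad
 \text{hence}\qquad3\tau-e=48\operatorname{Td}.
\]
The coefficients $\chi^p$ of the $\chi_y$-genus are integers, with
$\chi^0=\operatorname{Td}$ and $\chi^p=\chi^{4-p}$. Evaluating at
$y=\pm1$ gives $\tau-e=4\chi^1$.

Suppose $e\leq6$. Then $|\tau|\leq4$ and $|3\tau-e|<48$, so
$\operatorname{Td}=0$ and $e=3\tau$. The congruence $\tau\equiv e\pmod4$
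makes $\tau$ even. Therefore $\tau=2$, $e=6$ and $c_2^2=2$.

The intersection form is unimodular of rank four and signature two. It is
thus odd and indefinite, hence isomorphic to
$\operatorname{diag}(1,1,1,-1)$. The class $p_1/2=-c_2$ reduces to the Wu
class $w_4$. In this basis it is a vector $(a,b,c,d)$ with odd entries and
\[
 a^2+b^2+c^2-d^2=2.
\]
We claim that all such vectors are equivalent under isometries. Change
signs to make the entries positive. Reflection in $(1,1,1,1)$, which has
square two, replaces $d$ by $2d-(a+b+c)$. If $d>1$, then
\[
 d<a+b+c\leq\sqrt{3d^2+6}<3d,
\]
so the reflection decreases $|d|$. We end at $d=1$, where $a=b=c=1$. This
proves the claim.

The manifold $M_0$ also has $b_4=4$ and signature two. Its class $p_1/2$
is the sum of generators of $H^4$ of the two copies of $\HP$, so it is
characteristic of square two. By the claim, $M$ and $M_0$ have isomorphic
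invariants. Wall's theorem gives $M\cong M_0\#\Sigma$ for a homotopy
sphere $\Sigma$, which is absorbed by a summand $\HP$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Sections~\ref{sec:periods}--\ref{sec:global} to the datum
\eqref{eq:datum}, for which $g=3$. This gives a compact complex fourfold
$X$ satisfying (i) and (ii). By Theorem~\ref{thm:arithmetic} and
Proposition~\ref{prop:connectivity}, $X$ is $3$-connected with Euler
characteristic six. Proposition~\ref{prop:smallest} identifies it with
$M_0$ and gives (iv).

Proposition~\ref{prop:reduction} gives (iii). It also shows that
subbundles $K$ of different degrees yield non-biholomorphic fourfolds.
Infinitely many degrees occur by Proposition~\ref{prop:periods}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all-dimensions}]
Use the datum of Proposition~\ref{prop:all-ranks} with $g=n-1$, and apply
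Propositions~\ref{prop:connectivity}(i) and~\ref{prop:reduction}.
\end{proof}

When $n=3$, the resulting manifold is $2$-connected with Euler
characteristic two. It is therefore a homotopy six-sphere, and hence
diffeomorphic to $S^6$.

\paragraph{Further questions.}
Every closed $3$-connected almost complex eight-manifold satisfies
$3\tau-e=48\operatorname{Td}$. We do not know whether those with
$\operatorname{Td}=0$ and $e>6$ are complex, nor whether any with nonzero
Todd genus is. We also do not know whether $M_0$ has a complex structure
of algebraic dimension zero, as $S^6$ does \cite{ViaclovskyK3}.

\end{document}
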